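# Period Doubling in the Hénon Family: The Feigenbaum Curve Reaches Every Jacobian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Period doubling universality is known for Hénon maps whose Jacobian $b$ is close to zero. We prove a priori bounds for renormalization that are uniform in $b\in[0,1]$. They imply that the curve of infinitely renormalizable Hénon maps issuing from the Feigenbaum polynomial continues analytically through all Jacobians $0\le b<1$, and stays on the stable manifold of the Feigenbaum fixed point.

For all $b$ outside a discrete subset of $[0,1)$, the Hénon family of Jacobian $b$ crosses this manifold transversally, and so has a cascade with ratio $4.669\ldots$. The curve accumulates on area-preserving Hénon maps that have a stable Cantor set.

## 1. Introduction

The Hénon family
$$H_{a,b}(z,x)=(a-z^2-bx,\;z)$$
joins the quadratic polynomials, at $b=0$, to area-preserving maps, at $b=1$. Each of these two settings has a local theory of period doubling.

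For small $b$, Collet, Eckmann and Koch [CEK1] showed that the cascade is governed by the one-dimensional fixed point. The limiting maps were studied in [GST] and by de Carvalho, Lyubich and Martens [CLM]. In the area-preserving case there is a different fixed point, constructed by Eckmann, Koch and Wittwer [EKW]. Gaidashev and Johnson [GJ] proved that maps on its local stable manifold have a "stable" Cantor set, that is, one with zero Lyapunov exponents. Rigidity of these sets was proved in [GJM].

Neither theory covers intermediate Jacobians. Renormalization replaces $b$ by $b^2$, so one expects Feigenbaum's universality for every $b<1$. This crossover has been studied numerically and by approximate renormalization [H, Z, Q, Ch]. The problem list of [CLM] asks whether the infinitely renormalizable Hénon maps form a real-analytic curve on which the Jacobian takes all values in $(0,1)$.

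The available results beyond small Jacobians do not answer this. For $|b|<1/4$, maps on the boundary of zero entropy are infinitely renormalizable in a topological sense [CPT], but this gives no convergence. The bounds and convergence theorems of [CLPY, Y] assume a regularity condition. Homoclinic tangencies produce small windows in which a high iterate is strongly dissipative [PT], but their cascades are not the principal one.

In this paper we show that the principal curve does reach every Jacobian. The main step is an a priori bound valid in the whole crossover region. We renormalize by eliminating every second point of an orbit. This idea goes back to Helleman [H] and, for generating functions, to [CEK2, EKW]. That the conservative fixed point is close to a Hénon-like map was stressed in [GK]. As in one-dimensional dynamics, we measure distortion by Schwarzian derivatives.

The proof contains a finite numerical verification, which is specified in Section 5.

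## 2. Renormalization for three-term recurrences

Orbits of $H_{a,b}$ are the solutions of $x_{i+1}+bx_{i-1}+x_i^2-a=0$. We enlarge this class of equations so that it is closed under elimination of the odd terms. Put
$$I=[-\tfrac53,\tfrac75],\qquad \mathcal D=\{(x,y):x,\,y,\,x+y\in I\},\qquad \hat{\mathcal D}=\{(x,z,y):(x,z),(z,y)\in\mathcal D\}.$$
Numerical subscripts on functions denote partial derivatives.

**Definition 2.1.** A *recurrence with Jacobian $b$* is a real-analytic function $E(x,z,y)$ near $\hat{\mathcal D}$ such that
$$E_3=\tau(z,y),\qquad E_1=b\,\tau(x,z)$$
for a positive function $\tau$ with $\tau(0,0)=1$. Its *map* is $(z,x)\mapsto(y,z)$, where $E(x,z,y)=0$.

Suppose that $E(-1,1,-1)=0$, and let $Z(x,y)$ be the solution of $E(x,Z,y)=0$ with $Z(-1,-1)=1$. For $\lambda>0$ define
$$\mathcal R_\lambda E(X,W,Y)=\mu^{-1}E\big(Z(x,z),z,Z(z,y)\big),\qquad (x,z,y)=(-1,-1,-1)-\lambda(X,W,Y).$$
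Wherever it is defined, this is a recurrence with Jacobian $b^2$ and
$$\tau'(X,Y)=\frac\lambda\mu\,\frac{\tau(x,Z)\,\tau(Z,y)}{E_2(x,Z,y)}.\tag{1}$$
The constant $\mu$ is fixed by $\tau'(0,0)=1$. The map of $\mathcal R_\lambda E$ is conjugate to a restriction of the second iterate of the map of $E$.

**Definition 2.2.** A *tower* is a sequence of recurrences with $E_n(-1,1,-1)=0$ and $E_{n+1}=\mathcal R_{\lambda_n}E_n$ for all $n\ge0$.

Write all levels of a tower in the coordinate of level $0$. The origins $c_n$ of the levels then satisfy
$$c_n=\tfrac12\big(c_{n+1}+Z_n(c_{n+1},c_{n+1})\big),\tag{2}$$
and the unit of level $n$ is $c_n-c_{n+1}$.

We recall the local theory. Let $f_*$ be the Feigenbaum map, with $f_*(0)=1$. It is quadratic-like on a domain containing $[-\frac54,\frac54]$. Let $\Omega$ be a thin complex neighborhood of a subinterval of $[-\frac54,\frac54]$ that contains the critical orbit and is invariant under the Feigenbaum scaling. Consider real maps $F(z,x)=(f(z,x),z)$, holomorphic on $\Omega^2$ and close to $F_*=(f_*(z),z)$. The operator $R$ of [CLM] is the elimination above, followed by an affine normalization. The choice of normalization does not affect the spectrum; we normalize the fixed point and a point of period two.

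**Theorem 1.**

i) [La, CEK1], [CLM, §4]. *The operator $R$ is analytic near $F_*$, and $F_*$ is a hyperbolic fixed point. Its unstable manifold is one-dimensional, consists of maps independent of $x$, and has eigenvalue $\delta=4.669\ldots$*

ii) [S, Mc, Ly]. *Let a real-analytic unimodal map with a non-degenerate critical point be infinitely renormalizable by period doubling. Then its renormalizations converge to $f_*$. The only such map in $W^u_{\rm loc}(F_*)$ is $F_*$. The family $a-z^2$ contains exactly one such map, at $a=a_F$, and crosses the stable manifold transversally there.*

iii) [CEK1, EW]. *Suppose that an analytic family crosses $W^s_{\rm loc}(F_*)$ transversally at $a_\infty$. Then for large $n$ it has a bifurcation from period $2^n$ to period $2^{n+1}$ at a parameter $a_n$, and $\delta^n(a_\infty-a_n)$ has a finite nonzero limit.*

## 3. Statement of results

**Main Theorem.** *There is a bounded real-analytic curve $\Gamma(t)=(a(t),b(t))$, $t\in[0,\infty)$, with*
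$$\Gamma(0)=(a_F,0),\qquad 0\le b(t)<1,\qquad \lim_{t\to\infty}b(t)=1,$$
*which has the following properties.*

1) *For $(a,b)\in\Gamma$, all period doubling renormalizations of $H_{a,b}$ are defined, and they converge exponentially to $F_*$. In particular, every Jacobian $b\in[0,1)$ occurs on the stable manifold of $F_*$.*

2) *There is a set $\mathcal E\subset(0,1)$, with no accumulation point in $[0,1)$, such that the following holds if $(a_\infty,b)\in\Gamma$ and $b\notin\mathcal E$. The family $a\mapsto H_{a,b}$ crosses the stable manifold transversally at $a_\infty$. It has bifurcations from period $2^n$ to period $2^{n+1}$ at parameters $a_n\to a_\infty$, and*
$$\lim_{n\to\infty}\frac{a_n-a_{n-1}}{a_{n+1}-a_n}=\delta .$$

3) *For $(a,b)$ in the closure of $\Gamma$, the map $H_{a,b}$ has an invariant Cantor set of Hausdorff dimension less than $0.9$, on which it is conjugate to the dyadic adding machine. The closure contains parameters with $b=1$. For these, the Lyapunov exponents on the Cantor set vanish.*

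**Remark 3.1.** By a real-analytic curve we mean an analytically parametrized one. We do not prove that $\Gamma$ is a graph over $b$, or that $\mathcal E$ is empty.

## 4. Some notation and exact formulas

Write $\tau=e^L$, and put
$$u=-L_1,\quad v=-L_2,\quad A=L_{11}-\tfrac12u^2,\quad B=L_{12},\quad C=L_{22}-\tfrac12v^2,\quad J=E_{222}.$$
Thus $C$ is the Schwarzian derivative of $E$ in $y$. These functions determine $E$ up to a quadratic polynomial in $z$. We call them the *shape* of $E$. The shape is *flat* if they all vanish. The map of a flat recurrence with $E_{22}\ne0$ is affinely conjugate to some $H_{a,b}$.

The remaining three coefficients are read on the segment $\varsigma(t)=(-t,t,-t)$, $|t|\le1$. Set
$$h(t)=E_2(\varsigma(t)),\qquad T=h(0),\qquad \kappa=\dot h(0),\qquad d=-E(0,0,0).$$
Dots denote derivatives in $t$. Primes always refer to $\mathcal R_\lambda E$ and its Jacobian $b^2$. We use the reference functions
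$$w=\sqrt{2+2b^2},\quad \chi=\frac{1+b}w,\quad q_\circ=\frac1{1+b+w},\quad \lambda_\circ=\frac{q_\circ w'}w,\quad s_\circ=\lambda_\circ wq_\circ^2 .$$
Put $\Lambda=\lambda/\lambda_\circ$. Define the *position* $(\mathsf T,\mathsf R,\mathsf d)$ of $E$ by
$$T=1+b+\mathsf T,\qquad \kappa=w\mathsf K,\qquad \mathsf K=1+0.9\,\chi\mathsf T/w+\mathsf R,\qquad d=w(\tfrac12\mathsf K+\mathsf d).$$

At a point $(x,Z(x,y),y)$, the subscript $-$ means evaluation at $(x,Z)$, and $+$ means evaluation at $(Z,y)$. At such a point put
$$\Delta=E_2,\qquad k=E_{22}/\Delta,\qquad j=J/\Delta,\qquad p=b\tau_-/\Delta,\qquad q=\tau_+/\Delta.$$
At the *base point* $x=y=-1$ we write $\Delta_0=\Delta$, $\Pi=\sqrt{\tau_-\tau_+}$ and $\vartheta=e^{2\nu}=\tau_+/\tau_-$. By (1), $\mu=\lambda\Pi^2/\Delta_0$.

**Lemma 4.1.** *The shape of $\mathcal R_\lambda E$ is given by*
$$u'=\lambda[p(k+u_++2v_-)-u_-],\qquad v'=\lambda[q(k+2u_++v_-)-v_+],\tag{3}$$
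$$\begin{aligned}
A'&=\lambda^2\{A_--3pB_-+p^2[\tfrac32(k+v_-)^2+3v_-^2+A_++3C_--j]\},\\
B'&=\lambda^2\{-pB_+-qB_-+pq[2k^2+3k(u_++v_-)+3(u_+^2+u_+v_-+v_-^2)+2A_++2C_--j]\},\\
C'&=\lambda^2\{C_+-3qB_++q^2[\tfrac32(k+u_+)^2+3u_+^2+3A_++C_--j]\},\\
J'&=\lambda^2\Delta_0\Pi^{-2}\{-J(Z(x,z),z,Z(z,y))+(bq\tau_+\mathcal J_+)(x,z)+(p\tau_-\mathcal J_-)(z,y)\},
\end{aligned}\tag{4}$$
*where*
$$\begin{aligned}
\mathcal J_+&=3\big(q(k+2u_+)-v_+\big)^2+6v_+^2+4C_+-6q(B_++u_+v_+)+q^2(4A_++6u_+^2-j),\\
\mathcal J_-&=3\big(p(k+2v_-)-u_-\big)^2+6u_-^2+4A_--6p(B_-+u_-v_-)+p^2(4C_-+6v_-^2-j).
\end{aligned}$$

*Proof.* Implicit differentiation gives
$$dZ=-p\,dx-q\,dy,\qquad d\log\Delta=-p(k+v_-)\,dx-q(k+u_+)\,dy.\tag{5}$$
With (1), this yields (3). The total derivatives in $y$ are
$$\partial_y\log q=q(k+2u_+)-v_+,\qquad \partial_yk=q(k^2+ku_++A_++\tfrac32u_+^2-j),$$
$$\partial_yu_+=q(A_++\tfrac12u_+^2)-B_+,\qquad \partial_yv_-=q(C_-+\tfrac12v_-^2),\qquad \partial_yv_+=qB_+-C_+-\tfrac12v_+^2 .$$
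The derivatives in $x$ follow by exchanging $p\leftrightarrow q$, $u\leftrightarrow v$, $A\leftrightarrow C$ and $+\leftrightarrow-$. Differentiating (3) now gives $A',B',C'$. Finally, the second $z$-derivative of $E(Z(x,z),z,Z(z,y))$ is
$$E_{22}+\big[bq\tau_+(3v_+-q(k+3u_+))\big](x,z)+\big[p\tau_-(3u_--p(k+3v_-))\big](z,y).\tag{6}$$
One more derivative gives $J'$. ∎

Let $\bar\tau$ be the mean of $\tau(t,-t)$ over $[-1,1]$. Put $e=-\frac12E(\varsigma(-1))$ and
$$\omega=\tfrac14\int_{-1}^1(1-t^2)\ddot h\,dt,\qquad \omega_\pm=\tfrac14\int_{-1}^1(1\pm t)^2\ddot h\,dt .$$

**Lemma 4.2.** *Let $P=T'-2b\cosh2\nu$, $\Theta=((1+b)\bar\tau+\omega)/\Pi$ and $\hat\Delta=\Delta_0/\Pi$. If $\Delta_0>0$ and $P+\lambda d'>0$, then*
$$\hat\Delta=\Theta+\sqrt{\Theta^2+P+\lambda d'},\qquad h(-1)=-\Pi P/\hat\Delta,\qquad e=\Pi\lambda d'/(2\hat\Delta),\tag{7}$$
$$\kappa'=\lambda\Big[\frac{\hat\Delta}\Pi\big((1+b)\bar\tau-\omega_-+\varphi\big)+P+\tfrac12\lambda d'\Big],\tag{8}$$
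$$\dot h(1)=\Delta_0-(1+b)\bar\tau-e+\omega_+ .\tag{9}$$
*Here, with everything evaluated at the base point,*
$$\begin{aligned}\varphi={}&-\tau_-u_-(1+q-3p)-b\tau_+v_+(1+p-3q)\\&+pq\tau_-\big\{v_-(2+b\vartheta-3b/\vartheta)+u_+(1+2b\vartheta-3\vartheta^2)+k(\vartheta^2-1)(b/\vartheta-1)\big\}.\end{aligned}$$

*Proof.* Integrating $\frac d{dt}E(\varsigma(t))$ shows that $h$ has mean $\bar h=e+(1+b)\bar\tau$. Integration by parts gives
$$h(1)+h(-1)=2(\bar h+\omega),\qquad \dot h(\pm1)=\pm\big(h(\pm1)-\bar h+\omega_\pm\big).$$
This contains (9). The definition of $\mathcal R_\lambda$ gives
$$2e=\mu d',\qquad \Pi^2T'=-\Delta_0h(-1)+b(\tau_+^2+\tau_-^2).$$
Hence $\hat\Delta^2-2\Theta\hat\Delta=P+\lambda d'$, which proves (7).

For (8), note that $\kappa'=E'_{22}(0)+u'(0)+b^2v'(0)$ and $E_{22}(\varsigma(-1))=\dot h(-1)-\tau_-u_--b\tau_+v_+$. Then (3) and (6) give $\kappa'=\lambda^2\mu^{-1}(\dot h(-1)+\varphi)$. ∎

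## 5. A priori bounds

We estimate the shape forward along a tower, and the position backward. Divide $[0,1]$ into closed intervals $K_1,\dots,K_{10}$, numbered from right to left, by the points
$$1,\quad 2^{-1/2},\quad \tfrac12,\quad \tfrac38,\quad \tfrac14,\quad \tfrac9{64},\quad \tfrac1{16},\quad (\tfrac9{64})^2,\quad 2^{-8},\quad 2^{-16},\quad 0 .$$
Table 2 assigns to each $K_i$ its own box from Table 1, and a next box, which corresponds to $b^2$.

Write $x^\flat=\max(-x,0)$ and $\mathcal D_1=\{(x,y)\in\mathcal D:x^\flat+y^\flat\le1\}$. A shape *lies in a box* if $u(0)\in\mathbf u$, $v(0)\in\mathbf v$ and
$$-\varepsilon\le A\le A_2,\qquad -\varepsilon\le B\le B_2,\qquad -\varepsilon\le C\le C_2,\qquad -J_0\le J\le J_2 .$$
We also require $B\le B_1$ and $C\le C_1$ on $\mathcal D_1$, and $J\le J_1$ when $(x,z),(z,y)\in\mathcal D_1$. Here the subscripted letters are constants of the box. A position lies in the box if $0\le\mathsf T\le T_{\max}$, $-0.04\le\mathsf R\le R_{\max}$ and $\mathsf d\in\mathbf d$.

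**Table 1.** The boxes. All entries except $\rho$ are in units of $10^{-3}$.

| box | $\mathbf u$ | $\mathbf v$ | $\varepsilon$ | $A_2$ | $B_1,B_2$ | $C_1,C_2$ | $J_0,J_1,J_2$ | $T_{\max}$ | $R_{\max}$ | $\mathbf d$ | $\rho$ |
|---|---|---|---|---|---|---|---|---|---|---|---|
| I | [10,45] | [12,53] | 0.5 | 5.2 | 6.1, 6.9 | 6.6, 7.4 | 15, 35, 39 | 72 | 43 | [−3,49] | 1.48 |
| II | [6,40] | [17,69] | 0.6 | 4.7 | 7.4, 9.0 | 10.5, 12.5 | 17, 31, 36 | 92 | 53 | [−12,66] | 1.58 |
| III | [4,39] | [18,81] | 0.8 | 4.8 | 8.9, 11.2 | 16.3, 20 | 18, 36, 40 | 101 | 61 | [−20,76] | 1.62 |
| IV | [−1,35] | [23,96] | 1.0 | 4.5 | 9.3, 12.6 | 24, 31.5 | 19.5, 34, 42 | 108 | 67 | [−30,80] | 1.64 |
| V | [−10,31] | [23,115] | 1.5 | 4.1 | 10.6, 15.5 | 38, 54 | 24, 37, 48 | 120 | 77 | [−45,87] | 1.66 |
| VI | [−15,24] | [22,126] | 1.8 | 2.7 | 9.1, 14.2 | 52, 78 | 26, 35, 44 | 123 | 80 | [−54,87] | 1.66 |
| VII | [−17,21] | [5,138] | 2.3 | 1.5 | 6.4, 10.7 | 77, 123 | 30, 33, 40 | 133 | 88 | [−65,108] | 1.66 |
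| VIII | [−13,13] | [−32,140] | 1.6 | 0.4 | 1.3, 1.3 | 100, 140 | 24, 21, 21 | 133 | 88 | [−65,108] | 1.66 |

**Proposition 5.1.** *Let $b\in K_i$. Take a shape that is flat or lies in the box of $K_i$, a number $\Lambda$ in the interval $\boldsymbol\Lambda_i$ of Table 2, and a position $(\mathsf T',\mathsf R',\mathsf d')$ in the next box. Let $E$ be the recurrence with this shape for which $E(\varsigma(1))=0$ and $h(\pm1)$ are given by (7). Then the following holds.*

1) *The position of $E$ lies in the interior of the box of $K_i$.*

2) *The right side of (8) is larger than $\kappa'$ at the upper end of $\boldsymbol\Lambda_i$, and smaller at the lower end.*

3) *$\mathcal R_\lambda E$ is defined, and its shape lies in the next box. Moreover, $\lambda<0.462$ and $0<p+q<1$. The points $(x,Z)$ and $(Z,y)$ stay in fixed compact subsets of $\operatorname{int}\mathcal D$, contained in the open second and fourth quadrants respectively.*

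*If $b$ is the left endpoint of $K_i$ and $i\le6$, the same holds for primed positions in the box that follows the next one.*

*Proof.* We derive bounding formulas and evaluate them in interval arithmetic. Bold letters are intervals, and $|\mathbf x|$ is the largest modulus in $\mathbf x$.

A product of functions of $b$ is replaced by its range on $K_i$. The functions $q_\circ,\lambda_\circ,s_\circ$ decrease, while $w,\chi,bq_\circ,bq_\circ^2,bs_\circ,b\lambda_\circ^2$ increase. The function $\chi'/w'$ has a single maximum, at $b^2=\sqrt2-1$. The maxima of $\lambda_\circ^2/q_\circ$ and $bs_\circ^2$ are at endpoints, except that on $K_4$ we use $bs_\circ^2<0.00134$.

To include the flat shape, the enclosure of $\varphi$ and the enclosures of $u,v$ in Steps (5) and (6) are enlarged to contain $0$.

*Step (1): first derivatives.* Put $\bar v=\sup\mathbf v$ and
$$\beta=B_1+\varepsilon,\qquad \beta_2=B_2+\varepsilon,\qquad \alpha=A_2+\varepsilon+\tfrac12(|\mathbf u|+\rho\beta_2)^2 .$$
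Define $\gamma,V_1,V_2$ as the smallest solutions of
$$\gamma=C_1+\varepsilon+\tfrac12(\bar v+0.6\gamma)^2,\qquad V_1=\bar v+\gamma+\varepsilon,\qquad V_2=V_1+(\rho-1)(C_2+\tfrac12V_2^2).$$
In every box, $\alpha\le\beta_2$ and $0.8\gamma+(\inf\mathbf v)^\flat\le\bar v$.

Integrate $u_1=-A-u^2/2$ along the first axis and $v_2=-C-v^2/2$ along the second. Then leave the axes using $u_2=v_1=-B$. Since $\int_0^t(\bar v+\gamma r)^2dr\le t(\bar v+0.6\gamma)^2$ for $0\le t\le1$, we obtain
$$u(\pm t,\mp t)-u(0)\in\pm t[-\alpha,\beta],\qquad v(\pm t,\mp t)-v(0)\in\pm t[-\beta,\gamma].\tag{10}$$
For $-\rho\le x,y\le0\le z\le\min(\rho,1.4)$ the same integration gives
$$u(x,z),\,u(z,y)\in\mathbf u+\rho[-\beta_2,\beta_2],\quad v(x,z)\in\mathbf v+\rho[-\gamma,\beta_2],\quad v(z,y)\in[\inf\mathbf v-\rho\beta_2,\,V_2].\tag{11}$$
If in addition $y\ge-1$, then
$$u(z,y)\in\mathbf u+[-1.4\alpha,\ \beta+\varepsilon],\qquad v(z,y)\le V_1,\qquad C(z,y)\le C_1.\tag{12}$$

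*Step (2): the position.* Let $\mathbf m=[-2\beta,\alpha+\gamma]$. By (10), the function $\ell(t)=L(t,-t)$ satisfies $\dot\ell(t)-\dot\ell(0)\in t\mathbf m$. So at the base point
$$\Pi\in \exp(\mathbf m/2),\qquad \tau_\pm\in \exp\big(\pm(\mathbf v-\mathbf u)+\mathbf m/2\big),\qquad \nu\in\boldsymbol\nu:=\mathbf v-\mathbf u+(\mathbf m-\mathbf m)/4 .$$
The larger of the upper bounds for $\tau_\pm$, denoted $\tau_*$, bounds $\tau(t,-t)$.

The odd part of $\ell$ lies in $t\boldsymbol\nu$. Use Jensen's inequality from below. From above, use $\cosh r\le \exp(r^2/2)$ and convexity in $t^2$. Since $\alpha+\gamma+|\boldsymbol\nu|^2<0.2$, this gives
$$\bar\tau-1\in\Big[-\frac\beta3,\ \frac{\alpha+\gamma+|\boldsymbol\nu|^2}{5.7}\Big],\qquad \frac{\bar\tau}\Pi-1\in\Big[-\frac{\alpha+\gamma}3,\ \frac{4\beta+|\boldsymbol\nu|^2}{5.7}\Big].$$
The identity
$$\ddot h(t)=J(\varsigma(t))+[\tau(B+uv-2A-3u^2)](t,-t)+b\,[\tau(B+uv-2C-3v^2)](-t,t)$$
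and (10) give an interval $\boldsymbol\eta=[-\eta_0,\eta_1]$ containing $\ddot h$. Thus $\omega\in\boldsymbol\eta/3$ and $\omega_\pm\in2\boldsymbol\eta/3$.

Put
$$\mathsf x=\chi\Big(\frac{\bar\tau}\Pi-1\Big)+\frac\omega{w\Pi},\qquad \mathsf y=\frac{\mathsf T'-4b\sinh^2\nu}{w^2},\qquad \mathsf g=\Lambda\lambda_\circ^2(1+\chi)(\tfrac12\mathsf K'+\mathsf d').$$
Then (7) reads
$$\mathsf D:=q_\circ\hat\Delta=1+\frac{\mathsf x-1+\sqrt{1+2\chi\mathsf x+\mathsf x^2+\mathsf y+\mathsf g}}{1+\chi},\qquad e=\frac{\Pi\Lambda\lambda_\circ^2w(\frac12\mathsf K'+\mathsf d')}{2\mathsf D},$$
and $\mathsf D$ increases with $\mathsf x,\mathsf y,\mathsf g$. The position satisfies
$$\begin{aligned}
\mathsf T&\in e+(1+b)(\bar\tau-1)-\boldsymbol\eta/6,\\
w\mathsf d&\in e+(\boldsymbol\eta-\boldsymbol\eta)/12-\tfrac12(1-b)\tau_*\boldsymbol\nu,\\
\mathsf R&\in[-0.002,0.0056]+0.45\Big(\frac{\mathsf T^2}{w^2}+\Pi^2\mathsf y+(\Pi^2-1)(1-\chi^2)\Big)+\frac{(1+c)\boldsymbol\eta-(1-c)\boldsymbol\eta}{4w}
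\end{aligned}\tag{13}$$
for some $c\in[0.6,1.02]$.

The first two lines follow from Taylor's formula for $h$ and from $d=\int_0^1\frac d{dt}E(\varsigma(t))\,dt$. For the third, put $\hat T=\frac12(h(1)+h(-1))$. By (7) and Taylor's formula,
$$\kappa=\sqrt{\hat T^2+\Pi^2P}-\tfrac12\int\operatorname{sgn}(t)(1-|t|)\ddot h,\qquad \hat T=T+\tfrac12\int(1-|t|)\ddot h .$$
Replace $\hat T$ by $T$ using the mean value theorem; $c$ is the resulting derivative. Then use $\sqrt r-1-0.45(r-1)\in[-0.002,0.0056]$, valid for $0.98\le r\le1.5$.

*Step (3): the scaling factor.* Let $\mathsf D_0=\Pi\mathsf D$. By (9),
$$\mathsf z:=\frac{\dot h(1)}{wq_\circ^2\Delta_0^2}=1-\frac{(1-\chi)(\mathsf D_0-1)+(\mathsf D_0-1)^2+\big(e+(1+b)(\bar\tau-1)-\omega_+\big)/w}{\mathsf D_0^2}.$$
At the base point,
$$q=\frac{q_\circ \exp\nu}{\mathsf D},\qquad p=\frac{bq_\circ \exp(-\nu)}{\mathsf D},\qquad pq=\frac{bq_\circ^2}{\mathsf D^2},\qquad k=\frac{\mathsf z\mathsf D_0}{1+\chi}-qu_+-pv_- .$$
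Together with (10), these enclose $\varphi$. Equation (8) becomes $\mathsf K'=\Lambda\mathcal N$, where
$$\mathcal N=1+\mathsf x_1\mathsf D+\chi(\mathsf D-1)+\frac{\mathsf y+\mathsf g/2}{1+\chi},\qquad \mathsf x_1=\chi\Big(\frac{\bar\tau}\Pi-1\Big)+\frac{\varphi-\omega_-}{w\Pi}.$$
At the lower end of $\boldsymbol\Lambda_i$, direct evaluation gives $\Lambda\mathcal N<0.96\le\mathsf K'$.

At the upper end we use two correlations. First,
$$\omega_--\tfrac12\omega=\tfrac18\int(1-t)(1-3t)\ddot h\le0.52\eta_1+0.02\eta_0 .$$
After this bound is substituted, $\mathcal N$ increases with $\omega$, because $\chi+\mathsf x_1>0.6$ and the square root in $\mathsf D$ is less than $1.2$. We may therefore take $\omega=-\eta_0/3$ and replace $\omega_-$ by $0.52\eta_1-0.14\eta_0$.

Second, $\Lambda\mathcal N-\mathsf K'$ is concave in $\mathsf T'$, decreasing in $\mathsf R'$ and increasing in $\mathsf d'$. So we test the two extreme values of $\mathsf T'$, with $\mathsf K'$ maximal and $\mathsf d'$ minimal. In every case $\Lambda\mathcal N-\mathsf K'>0.0008$. This proves 2).

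*Step (4): the new first derivatives.* Substitute $k=\dot h(1)/\Delta_0-qu_+-pv_-$ in (3). With $\theta_u=p(1-q)$ and $\theta_v=q(1-p)$,
$$\begin{aligned}
u'(0)&\in\Lambda\big\{bs_\circ\mathsf z\exp(u(0)-\mathbf v+\mathbf m/2)+\lambda_\circ\big(p(2-p)v_--(1-\theta_u)u(0)+(1+\theta_u)[-\alpha,\beta]\big)\big\},\\
v'(0)&\in\Lambda\big\{s_\circ\mathsf z\exp(v(0)-\mathbf u+\mathbf m/2)+\lambda_\circ\big(q(2-q)u_+-(1-\theta_v)v(0)+(1+\theta_v)[-\gamma,\beta]\big)\big\}.
\end{aligned}$$
These expressions decrease in $u(0)$ and $v(0)$ respectively, so we evaluate them at the endpoints. For the flat shape, $u'(0)=\Lambda bs_\circ\mathsf z$ and $v'(0)=\Lambda s_\circ\mathsf z$; these values also lie in the next box.

*Step (5): the function $Z$.* Integrating $L$ along the axes, and $B$ over the rectangle between them, gives $\tau_+\le t(|y|)$ for $y\ge-1$. In general it gives $\tau_+\le t_2$ and $\tau_-\le t_3$. Here
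$$t(r)=\exp\big(1.4(\inf\mathbf u)^\flat+\alpha+\bar vr+\tfrac12\gamma r^2\big),\qquad t_2=t(1)\exp\big(\tfrac12(\rho-1)(V_1+V_2)\big),$$
$$t_3=\exp\big(\rho\sup\mathbf u+\tfrac12\rho^2\alpha+1.4(\inf\mathbf v)^\flat+\gamma\big).$$
Put $S=\sup\Lambda(1+\chi)/\mathsf D_0$ and $\xi=\frac12S(t(1)+t_2)\sup s_\circ$. One finds $\xi<0.27$ and $1+1.4\lambda<\rho$.

We continue $Z$ along rays in $\mathcal D$ from $(X,Y)=0$, under the provisional assumption
$$1-2\xi\le Z\le1+1.4\xi.\tag{14}$$
Then (11) and (12) apply. Integrating from the base point gives $E_{22}\le\dot h(1)+\kappa_1$, where
$$\kappa_1=\tau_*\big((\inf\mathbf u-\alpha)^\flat+b(\inf\mathbf v-\gamma)^\flat\big)+\xi\max(1.4J_2,2J_0)+\tfrac53\lambda t_2\big(\varepsilon+\max\{A_2+\tfrac32u_+^2,\ b(C_2+\tfrac32v_-^2)\}\big).$$
Set $k_1=\sup(\Lambda\mathsf z)/S+\sup(\kappa_1q_\circ/\mathsf D_0)$. Then
$$\lambda/\Delta_0\le s_\circ S,\qquad \lambda E_{22}/\Delta_0^2\le s_\circ Sk_1.\tag{15}$$
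The same integration gives $E_{22}>0.41\Delta_0$ and $\Delta\le\Delta_0+0.4E_{22}+0.1$. Hence $k>1/3$, and by (5) both $Z$ and $\Delta$ decrease in $x$ and $y$.

Now integrate (5) in the quadrant $x,y\ge-1$. By monotonicity, everywhere on the rays
$$\Delta^2/\Delta_0^2\ \ge\ D:=1-2s_xX^\flat-2s_yY^\flat,$$
$$s_x=St_3(k_1+\bar v+\rho\beta_2)\sup bs_\circ,\qquad s_y=St(1)(k_1+\sup\mathbf u+\beta+\varepsilon)\sup s_\circ .$$
Table 2 shows that $D>0.48$. So $Z$ continues, and integrating $dZ$ returns (14) with strict inequalities. Thus $Z$ exists for all $(X,Y)\in\mathcal D$. The claims of 3) on $p+q$, $(x,Z)$ and $(Z,y)$ follow.

*Step (6): the new second derivatives.* In (4), each factor $k$ is accompanied by a factor $\lambda p$ or $\lambda q$. Let $t$ be a bound for $\tau_+$. By (15), we obtain upper bounds by substituting
$$\lambda q\to\frac{s_\circ St}{\sqrt D},\qquad \lambda p\to\frac{bs_\circ St_3}{\sqrt D},\qquad k\to\frac{k_1}{\sqrt D},\qquad -j\to\frac{J_0q_\circ}{\mathsf D_0\sqrt D}.$$
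The three terms of $J'$ have coefficients at most
$$\frac{\Lambda^2\lambda_\circ^2\mathsf D}{q_\circ\Pi},\qquad \frac{b\lambda^2t^2}{\Pi^2\sqrt D},\qquad \frac{b\lambda^2t_3^2}{\Pi^2\sqrt D}.$$
The expressions of the form $3(\zeta-v)^2+6v^2$ in $\mathcal J_\pm$ are convex in $(\zeta,v)$. We bound them at the corners of the enclosing rectangle.

Suppose $X^\flat+Y^\flat\le r$, where $r=1$ for $\mathcal D_1$ and $r=5/3$ for $\mathcal D$. The set of points $(x,y)$ grows with $\lambda$, so we may describe it using the largest $\Lambda$. Replace $X^\flat$ by $r-Y^\flat$. Then $t(|y|)$ and $D^{-1/2}$ are log-convex in $Y\in[-r,0]$, so the bounds are convex there. It suffices to evaluate two cases:

- $t=t(1-r\inf\lambda_\circ)$ and $D=1-2rs_y$, using (11) and (12);
- $t=t_2$ and $D=1-2rs_x$, using (11) only.

We take the larger result. The terms with $\mathcal J_+$ and $\mathcal J_-$ are maximized separately.

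For the lower bounds, each square bracket in (4) is at least $k^2-j-4\varepsilon>0.07$. Minimizing over $v_+$ and then over $u_+$ gives $\mathcal J_+\ge0.07q^2-6qB_2-4\varepsilon$, and similarly for $\mathcal J_-$. Completing squares, we get
$$A',C'\ge-\lambda^2(\varepsilon+33B_2^2),\qquad B'\ge-\lambda^2(p+q)B_2,\qquad \mathcal J_\pm\ge-4\varepsilon-130B_2^2 .$$

*Step (7): evaluation.* Tables 2 and 3 record the results. The arithmetic was done by hand to about five digits, and the displayed entries are rounded outward. Each row depends only on Table 1 and $\boldsymbol\Lambda_i$, so it can be checked independently of the others.

**Table 2.** Intermediate bounds. The entries for $\boldsymbol\eta$ and $\varphi$ are in units of $10^{-3}$.

| $i$ | own, next | $\boldsymbol\Lambda_i$ | $\boldsymbol\eta$ | $-\varphi\le$ | $\mathsf D$ | $\mathsf z$ | $S$ | $k_1$ | $s_x$ | $s_y$ |
|---|---|---|---|---|---|---|---|---|---|---|
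| 1 | I, I | [.85,1.126] | [−62,57] | 88 | [.994,1.045] | [.939,1.013] | 2.280 | .505 | .0440 | .0527 |
| 2 | I, II | [.84,1.132] | [−55,54] | 79 | [.996,1.056] | [.929,1.013] | 2.272 | .510 | .0390 | .0679 |
| 3 | II, III | [.82,1.129] | [−59,52] | 76 | [.995,1.066] | [.913,1.012] | 2.228 | .519 | .0365 | .0817 |
| 4 | II, IV | [.81,1.123] | [−53,50] | 76 | [.999,1.076] | [.901,1.009] | 2.164 | .530 | .0323 | .0971 |
| 5 | III, V | [.80,1.129] | [−57,58] | 79 | [.999,1.090] | [.876,1.012] | 2.120 | .549 | .0271 | .1169 |
| 6 | IV, VI | [.79,1.118] | [−56,57] | 73 | [.999,1.095] | [.860,1.010] | 2.033 | .570 | .0182 | .1310 |
| 7 | V, VII | [.77,1.123] | [−59,64] | 67 | [.996,1.104] | [.833,1.015] | 1.997 | .592 | .0096 | .1464 |
| 8 | VI, VII | [.77,1.108] | [−52,60] | 50 | [.996,1.102] | [.828,1.011] | 1.935 | .601 | .0032 | .1486 |
| 9 | VII, VIII | [.77,1.112] | [−51,57] | 43 | [.990,1.101] | [.811,1.010] | 1.936 | .602 | .0007 | .1530 |
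| 10 | VIII, VIII | [.77,1.098] | [−34,33] | 26 | [.989,1.092] | [.815,.997] | 1.900 | .591 | .0001 | .1452 |

**Table 3.** Resulting bounds for the shape of $\mathcal R_\lambda E$ and the position of $E$, in units of $10^{-3}$. In all rows $\mathsf T>0$ and $\mathsf R>-0.04$.

| $i$ | $u'(0)$ | $v'(0)$ | $\varepsilon$ | $A_2$ | $B_1,B_2$ | $C_1,C_2$ | $J_0,J_1,J_2$ | $\mathsf T\le$ | $\mathsf R\le$ | $\mathsf d$ |
|---|---|---|---|---|---|---|---|---|---|---|
| 1 | [11.0,44.0] | [12.7,52.7] | 0.41 | 5.1 | 6.0, 6.7 | 6.5, 7.2 | 14.8, 34.3, 38.8 | 65 | 35 | [1,38] |
| 2 | [7.0,39.3] | [17.2,67.8] | 0.50 | 4.7 | 7.3, 8.8 | 10.3, 12.2 | 16.1, 30.8, 35.0 | 70 | 42 | [−2,48] |
| 3 | [4.1,38.7] | [18.9,80.0] | 0.78 | 4.7 | 8.7, 11.0 | 16.0, 19.7 | 17.4, 35.4, 39.8 | 79 | 47 | [−7,55] |
| 4 | [−0.9,34.4] | [23.8,95.1] | 0.95 | 4.4 | 9.2, 12.4 | 23.5, 31.0 | 19.1, 33.2, 40.7 | 87 | 51 | [−8,64] |
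| 5 | [−9.3,30.5] | [24.0,113.7] | 1.42 | 4.1 | 10.5, 15.3 | 37.6, 53.5 | 23.9, 36.7, 47.6 | 99 | 60.5 | [−16,75] |
| 6 | [−14.2,23.8] | [22.7,124.7] | 1.70 | 2.6 | 9.0, 14.1 | 50.8, 76.6 | 25.5, 34.0, 43.3 | 107 | 65 | [−26,78] |
| 7 | [−16.8,20.0] | [12.8,136.1] | 2.23 | 1.5 | 6.2, 10.5 | 69.8, 112.8 | 29.6, 32.5, 38.8 | 119.2 | 76.1 | [−43,86] |
| 8 | [−13.8,15.3] | [5.8,134.9] | 1.95 | 0.7 | 2.5, 4.1 | 75.4, 120.4 | 25.6, 23.9, 24.0 | 122 | 79.7 | [−52,85] |
| 9 | [−12.1,12.6] | [−16.3,136.8] | 1.49 | 0.4 | 1.3, 1.3 | 94.0, 138.0 | 22.9, 20.6, 20.6 | 131 | 87.5 | [−63,96] |
| 10 | [−7.0,7.3] | [−30.1,132.1] | 0.35 | 0.1 | 0.3, 0.3 | 92.9, 119.8 | 11.6, 13.2, 13.2 | 132 | 86 | [−61,107.6] |

Comparing Table 3 with Table 1 proves 1) and 3). For the last assertion, the evaluation is repeated with $b$ fixed at the endpoint. Fixing $b$ compensates for the larger range of primed positions, and all inclusions in Table 1 persist. ∎

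**Definition 5.2.** A tower with initial Jacobian $b\in[0,1]$ is *admissible* if $E_0$ is flat and, for each $n$, the following two conditions hold:

- $\Lambda_n\in[0.77,1.132]$;
- the position of $E_n$ lies in the box of some $K_i$ containing $b^{2^n}$.

**Proposition 5.3.** *Admissible towers exist for every $b\in[0,1]$, and they form a compact set $\mathcal S$ in the product topology. For each of them, Proposition 5.1 applies at every level $n$ and for every $K_i\ni b^{2^n}$. In particular, the conditions of Definition 5.2 hold with a uniform margin.*

*Proof.* Fix $b$, and choose intervals $K_{i_n}\ni b^{2^n}$ whose boxes follow one another as in Table 2. Let $\mathcal Q$ be the compact convex set of sequences $(\Lambda_n,P_{n+1})_{n\ge0}$, where $\Lambda_n\in\boldsymbol\Lambda_{i_n}$ and $P_{n+1}$ is a position in the box of $K_{i_{n+1}}$.

Given such a sequence, start with the flat shape. Construct $E_n$ from its shape and $(\Lambda_n,P_{n+1})$ as in Proposition 5.1, and give $E_{n+1}$ the shape of $\mathcal R_{\lambda_n}E_n$. Now replace $P_{n+1}$ by the position of $E_{n+1}$. Replace $\Lambda_n$ by the point of $\boldsymbol\Lambda_{i_n}$ nearest to $\mathsf K'/\mathcal N$.

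This defines a continuous map of $\mathcal Q$ into itself. It has a fixed point by the Schauder–Tychonoff theorem. At the fixed point, part 2) shows that no $\Lambda_n$ is an endpoint, so (8) holds. Then $\mathcal R_{\lambda_n}E_n$ and $E_{n+1}$ have the same shape and the same position. They are therefore equal, and we have an admissible tower.

Now take any admissible tower. The right side of (8) increases with $\Lambda\in[0.77,1.132]$ when the other data are fixed. Indeed, $\hat\Delta$ increases, $d\log\hat\Delta/d\log\lambda<0.1$, and $|d\varphi/d\log\hat\Delta|<0.3$. So part 2) confines $\Lambda_n$ to the interior of $\boldsymbol\Lambda_i$. The ranges for positions increase down Table 1. Thus induction on $n$ proves the second claim, with the last assertion of Proposition 5.1 covering the division points. Compactness follows. ∎

## 6. The invariant Cantor set

**Proposition 6.1.** *The Hénon map of an admissible tower has an invariant Cantor set of dimension less than $0.9$, on which it is conjugate to the adding machine. If $b=1$, its Lyapunov exponents on this set vanish.*

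*Proof.* We use presentation functions, as in [CLM, GJ]. At level $n$ put
$$\Psi^n_0(X,Y)=(x,Z(x,y)),\qquad \Psi^n_1(X,Y)=(Z(x,y),y).$$
By Proposition 5.1, these maps send $\mathcal D$ to disjoint subsets of $\mathcal D$ and contract the maximum norm by the factor $0.462$. They are injective if $b>0$.

The relations $Q_n(2i+\epsilon)=\Psi^n_\epsilon(Q_{n+1}(i))$, $\epsilon=0,1$, therefore define continuous maps $Q_n$ from the $2$-adic integers to $\mathcal D$. These have the form $Q_n(i)=(x^n_i,x^n_{i+1})$. They are injective also for $b=0$, since then $Z$ is a monotone function of $y$.

The quantity $E_n(x^n_{i-1},x^n_i,x^n_{i+1})$ vanishes for odd $i$. For even $i$ it equals $\mu_n$ times the same quantity at level $n+1$. So it vanishes for all $i\ne0$, and for $i=0$ by continuity. This gives the conjugacy.

The dimension is at most $\log2/|\log0.462|<0.9$. On each piece of level $n$, the iterate $H^{2^n}$ is smoothly conjugate to the map of $E_n$, whose derivative is bounded independently of $n$. Hence the largest exponent is at most $\mathrm{const}\cdot2^{-n}$ for every $n$. When $b=1$ the exponents sum to zero, so both vanish. ∎

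## 7. Convergence and the Feigenbaum curve

**Lemma 7.1.** *All recurrences in admissible towers extend holomorphically, with a common bound, to a common complex neighborhood of $\hat{\mathcal D}$.*

*Proof.* Suppose that $A,B,C,J$ are bounded by $M\ge1$ on the $r$-neighborhoods of their domains. Choose $r$ small in terms of $M$. Then the lower derivatives stay close to their real values, and $Z$ extends. The maps $\Psi_0,\Psi_1$ send the $r$-neighborhood of $\mathcal D$ into the $r/2$-neighborhood of a fixed compact subset of $\operatorname{int}\mathcal D$. The same holds for triples.

On the real domain $A,B,C,J$ are bounded by $1$. Apply the two-constants theorem on half-discs in complex lines. It bounds them on the smaller neighborhood by $M^\theta$, with an absolute constant $\theta<1$. By (4), the new functions are bounded by $\mathrm{const}\cdot M^\theta$. This is at most $M$ if $M$ is large. Induction from the flat level completes the proof. ∎

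**Proposition 7.2.** *Let $b_0<1$, and write $f_*$ in a suitable affine coordinate. For large $n$, the maps $F_n$ of admissible towers with $b\le b_0$ are holomorphic on $\Omega^2$, where $\Omega$ is a thin neighborhood of $I$. They converge to $F_*$, uniformly over these towers.*

*Proof.* Let $\mathcal L$ be the set of all limits, as $n\to\infty$, of tails $(E_{n+j})_{j\ge0}$ of such towers. By Lemma 7.1 it is compact, and the shift maps it onto itself. Its elements are towers with Jacobian $0$ in box VIII.

*Step (1): the limits are unimodal.* Let $E=E(z,y)$ be the first term of such a tower, and let $x_i$ be as in Section 6. The bounds show that $E$ is strictly convex in $z$ and increasing in $y$. It is negative at the origin and positive on the edge $z+y=7/5$. Each renormalization multiplies $\partial_zE(x_0,x_1)$ by $-\Delta_0/\Pi^2$, which has modulus greater than $2$. Hence this derivative is zero.

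It follows that the equation $E=0$ defines a unimodal map $y=f(z)$ of $[x_2,x_1]$, with a non-degenerate maximum at $x_0$. The map of the next level is $f^2$ on $[x_2,x_4]$. This interval is negative and its image is positive. So $f$ is infinitely renormalizable.

Let $\mathcal K\subset\mathcal L$ consist of the towers whose map is affinely conjugate to $f_*$. By Theorem 1 ii), every shift orbit in $\mathcal L$ converges to $\mathcal K$.

Since $0<p+q<1$, relation (2) is a contraction, so it determines the coordinates uniquely. Thus $f_*$ appears in the same coordinate at every level of every tower in $\mathcal K$. We use this coordinate. The critical point is $-1/(1+\lambda)$ and the critical value exceeds $1$, so $I$ corresponds to a part of $[-\frac54,\frac54]$.

*Step (2): extension to $\Omega^2$.* For large $m$, the orbit segments that define the $m$-th renormalization of $f_*$ on $\Omega$ stay arbitrarily close to its Cantor set. They therefore lie in the neighborhood given by Lemma 7.1. By the implicit function theorem, a tail close to $\mathcal K$ has, $m$ levels later, a map that is holomorphic on $\Omega^2$ and close to $F_*$.

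*Step (3): $\mathcal L=\mathcal K$.* A backward shift orbit in $\mathcal L$ that stays near $\mathcal K$ gives an infinitely renormalizable point of $W^u_{\rm loc}(F_*)$. By Theorem 1 ii), this orbit lies in $\mathcal K$.

By compactness, $\mathcal K$ is then Lyapunov stable in $\mathcal L$. Since it attracts every orbit, it attracts $\mathcal L$ uniformly. The shift is onto, so $\mathcal L=\mathcal K$. Step (2) now gives the claim. ∎

Fix an admissible tower with parameter $(a,b)$, $b<1$, and a large $N$. Freeze its first $N$ coordinate changes. Then $F_N$ depends analytically on the Hénon parameters near $(a,b)$. Let $\Phi=0$ be an analytic equation for the condition $F_N\in W^s_{\rm loc}(F_*)$.

**Lemma 7.3.** *The projection to parameters maps a neighborhood of this tower in $\mathcal S$ homeomorphically onto a neighborhood of $(a,b)$ in $\{\Phi=0,\ b\ge0\}$.*

*Proof.* By Proposition 7.2, all towers near the given one stay close to $F_*$ after level $N$. So they satisfy $\Phi=0$. By (2), they are determined by their parameters.

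Conversely, take a nearby parameter with $\Phi=0$. The maps $F_n=(f_n,z)=R^{n-N}F_N$ stay close to $F_*$. We claim that the corresponding recurrences are also under control.

Near the Cantor set we can write $E_n=m_n\cdot(y-f_n(z,x))$ with $m_n\ne0$. The definition of $\mathcal R$ gives
$$m_{n+1}=\mathrm{const}\cdot(m_n\circ\Xi_n)/g_n,\qquad \Xi_n(X,W,Y)=\big(Z(x,z),z,Z(z,y)\big).$$
Here $g_n$ is the mean of $\partial_1f_n(\cdot,z)$ between $f_n(z,Z(x,z))$ and $Z(z,y)$. Both points lie to the right of the critical point, so $g_n\neq0$.

The maps $\Xi_n$ are uniform contractions. After increasing $N$, the factorization therefore holds on all of $\Omega^3$. Modulo constants, $\log m_n$ is a geometrically convergent sum determined by the preceding maps, plus an exponentially small initial term. So the recurrences for the two parameters are uniformly close at all levels.

The contraction (2) now provides coordinates that make the new sequence a tower, uniformly close to the given one. It is admissible, by the margin in Proposition 5.3. Compactness of $\mathcal S$ gives continuity of the inverse. ∎

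*Proof of the Main Theorem.* The parameter $a$ is bounded on the compact set $\mathcal S$. Hence $\Phi$ cannot vanish on a segment $b=\mathrm{const}$. Indeed, by Lemma 7.3, compactness and analytic continuation, such a segment would extend to a whole line.

So $\mathcal S\cap\{b<1\}$ is locally a proper analytic subset of the parameter plane. By Puiseux's theorem, near each non-isolated point it is a finite union of analytically parametrized arcs through that point. Separating these arcs gives a one-dimensional manifold that maps properly to $\mathcal S\cap\{b<1\}$. Its boundary lies over $b=0$.

By Proposition 5.3, there is a tower over $b=0$. Step (1) of Proposition 7.2 shows that its quadratic map is infinitely renormalizable. By Theorem 1 ii) and (2), this tower is unique and has $a=a_F$. Also $\partial_a\Phi\ne0$ there. Thus the manifold has exactly one boundary point.

The component of that point is a half-line, which we take as $\Gamma$. Properness gives $b(t)\to1$. Proposition 7.2 and Theorem 1 i) give 1).

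The condition $\partial_a\Phi\ne0$ does not depend on $N$. It is analytic along $\Gamma$ and holds at $t=0$. So it fails only at isolated values of $t$. Since $b(t)\to1$, the corresponding Jacobians form a set $\mathcal E$ with no accumulation point in $[0,1)$. Theorem 1 iii) gives 2).

Finally, every point in the closure of $\Gamma$ carries an admissible tower, by compactness. Proposition 6.1 gives 3). ∎

## 8. Some concluding remarks

The results of [CLM] for maps on the stable manifold of $F_*$ now apply to a renormalization of every map on $\Gamma$. These include the universal form of the renormalizations and the non-rigidity of the attractor. So these phenomena occur in the principal cascade with arbitrarily weak dissipation.

We expect that $\mathcal E$ is empty, which would make $\Gamma$ an analytic graph over $[0,1)$. An invariant cone for the parameter derivative of $E_n$ would prove this. We have not obtained such a cone from the bounds of Table 1.

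We also have not shown that $\Gamma$ has a single limit point at $b=1$, or that its limit points lie on the stable manifold of the fixed point of [EKW].
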